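\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\tF}{\widetilde F}
\newcommand{\hF}{\widehat F}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{theoremmain}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

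\title[Exponential mixing for area-preserving coverings]{Exponential Mixing for Smooth Area-Preserving Coverings of the Two-Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $C^\infty$ non-invertible local diffeomorphisms $F$ of $\TT^2$ that preserve area. No skew product structure and no hyperbolicity are assumed. We prove that every such map homotopic to an expanding map mixes exponentially fast, and that its transfer operator has a spectral gap on a Hilbert space containing the H\"older functions of any prescribed exponent. If the linear part of $F$ is a saddle, the same holds unless a twisted coboundary equation has a solution. Both results come from a criterion valid in all homotopy classes. Leaving aside maps whose unstable direction does not depend on the past, the only obstructions to exponential mixing are a non-ergodic iterate and a singular stationary measure with a zero Lyapunov exponent.
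\end{abstract}

\maketitle

\section{Introduction.}

This paper concerns the rate of mixing of smooth non-invertible local diffeomorphisms $F$ of $\TT^2$ that preserve area. For skew products $(x,y)\mapsto(Tx,y+\tau(x))$ over an expanding map, Chen and Hu \cite{CH} proved that the transfer operator has a spectral gap unless $\tau$ is an essential coboundary. They suggested that this dichotomy might survive small perturbations which are no longer skew products. We show that in dimension two a dichotomy of this kind holds far from any skew product, and without any assumption of hyperbolicity.

If $F$ is homotopic to an expanding map, there is no exceptional case at all: \emph{every} such $F$ mixes exponentially. For example, $x\mapsto 2S(x)$ is exponentially mixing for every smooth area-preserving diffeomorphism $S$, such as the standard map at any parameter. If the linear part of $F$ is a saddle, the exceptional case is a twisted coboundary equation. In the remaining homotopy classes, which contain the skew products, we give a necessary and sufficient qualitative condition for exponential mixing, provided that the unstable direction is not a function of the point.

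These maps can have saddles, sources and homoclinic tangencies. Their transfer operators may fail to be quasi-compact on every Sobolev space $H^s$ with $s>0$ (Remark~\ref{Rsob}). The Hilbert space on which we find the gap interpolates between $H^s$ and an $L^2$ space with an unbounded weight built from the dynamics.

The proof has three parts. First, unstable manifolds in the plane are forced to cross, and this excludes singular measures near which area could linger. Second, we decompose the iterates of area exactly into pieces of bounded geometry. The decomposition turns this qualitative information into an exponential large deviation bound (Proposition~\ref{Pld}). Third, we embed the transfer operator in an analytic family. The family is controlled by symbol calculus on one side of a strip and by the large deviation bound on the other, and interpolation gives the gap.

Exponential mixing for compact extensions of expanding maps goes back to Dolgopyat \cite{Do}; see also Faure \cite{Fa} and Butterley and Eslami \cite{BE}. Zhang \cite{Zh} and Castorrini and Liverani \cite{CL} treated partially hyperbolic surface maps under transversality conditions. Tsujii \cite{Ts} introduced virtual expansion, a condition that gives quasi-compactness on $H^s$ without any splitting, and DeWitt and Dolgopyat \cite{DD} used a related condition for random diffeomorphisms. Such conditions must hold at every point, and they fail for some maps in every homotopy class.

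In another direction, Andersson \cite{An1} proved that an area-preserving non-invertible covering of $\TT^2$ is transitive if its linear part has no eigenvalue $\pm1$. The question behind that work, suggested by Pujals, was about ergodicity. Stable ergodicity was then obtained on open sets of maps defined by quantitative conditions on the derivative, by Andersson, Carrasco and Saghin \cite{ACS}, Lima, Obata and Poletti \cite{LOP}, and Andersson \cite{An2}. Our results give a rate of mixing for entire homotopy classes.

Several of our tools have well-known origins. The decomposition is a two-dimensional, measure-preserving form of Yomdin's reparametrizations \cite{Yo}. Its use is modelled on the geometric times of Burguet \cite{Bu} and the neutral blocks of Buzzi, Crovisier and Sarig \cite{BCS1}. The latter authors deduced exponential mixing for measures of maximal entropy of surface diffeomorphisms \cite{BCS2}, through symbolic dynamics. Topological crossings were used to prove uniqueness of SRB measures in \cite{RRTU}. The interpolation of analytic families is Stein's \cite{St}.

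Section~2 contains the statements and Section~3 the background. In Section~4 we derive the theorems from Propositions~\ref{Pld} and~\ref{Ptop}, which are proved in Sections~5 and~6. The proof of the decomposition, Lemma~\ref{Lpatch}, is left to Section~7.

\section{Statement of results.}

Throughout, $F:\TT^2\to\TT^2$ is a $C^\infty$ local diffeomorphism with $d\ge2$ sheets that preserves the Lebesgue measure $m$. Its action on $\pi_1(\TT^2)=\ZZ^2$ is a matrix $A$ with $|\det A|=d$. We fix a lift $\tF:\RR^2\to\RR^2$ and put $J_n=|\det DF^n|$, $J=J_1$. The \emph{transfer operator} is
\[
Lu(x)=\sum_{Fy=x}\frac{u(y)}{J(y)},
\]
and preservation of area means that $L1=1$. In particular $c_0:=\min\log J>0$.

\begin{definition}
We say that $L$ has a \emph{spectral gap} if for every $s>0$ there is a Hilbert space $\CH$, with continuous inclusions $H^s(\TT^2)\subset\CH\subset L^2(\TT^2)$, on which $L$ is bounded, $1$ is a simple eigenvalue, and the rest of the spectrum lies in a disc of radius less than $1$.

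We say that $F$ is \emph{exponentially mixing} if for every $\alpha>0$ there are $C>0$ and $\rho<1$ such that
\[
\Big|\int u\cdot v\circ F^n\,dm-\int u\,dm\int v\,dm\Big|\le C\rho^n\|u\|_{C^\alpha}\|v\|_{C^\alpha}.
\]
\end{definition}

Since $C^\alpha\subset H^s$ for $s<\alpha$, a spectral gap implies exponential mixing, even with $\|v\|_{L^2}$ in place of $\|v\|_{C^\alpha}$.

\begin{theoremmain}\label{Texp}
If both eigenvalues of $A$ have modulus greater than $1$, then $L$ has a spectral gap and $F$ is exponentially mixing.
\end{theoremmain}

If $A$ is not expanding and has no eigenvalue $\pm1$, it is a \emph{saddle}: its eigenvalues are irrational and satisfy $|\mu|<1<|\lambda|$. Let $\ell\neq0$ be a linear form with $\ell A=\mu\ell$. The function $\tau=\ell\circ(\tF-A)$ is $\ZZ^2$-periodic. We call it a \emph{twisted coboundary} if
\begin{equation}\label{cob}
\tau=\mu u-u\circ F\qquad\text{for some }u\in C^0(\TT^2,\RR).
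\end{equation}
For a skew product and $\ell(x,y)=y$ one has $\mu=1$, and \eqref{cob} is, up to a constant, the equation of \cite{CH}.

\begin{theoremmain}\label{Tsad}
If $A$ is a saddle, then at least one of the following holds:
\begin{enumerate}
\item $\tau$ is a twisted coboundary;
\item $L$ has a spectral gap and $F$ is exponentially mixing.
\end{enumerate}
\end{theoremmain}

Both theorems rest on a criterion that does not involve $A$. The \emph{backward chain} is the Markov chain $x_0,x_{-1},x_{-2},\dots$ that jumps from $x$ to $y\in F^{-1}x$ with probability $1/J(y)$. A probability measure $\nu$ is \emph{stationary} if $L^*\nu=\nu$; it is then $F$-invariant. The Lyapunov exponents $\chi_1\ge\chi_2$ of an invariant measure satisfy $\chi_1+\chi_2\ge c_0$, so $\chi_1>0$. Where $\chi_2\le0$, almost every past $(x_{-n})_{n\ge0}$ determines an unstable direction $E^u$ at $x_0$.

\begin{definition}
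A \emph{neutral measure} is an ergodic stationary measure $\nu\ne m$ with $\chi_2(\nu)=0$. The map $F$ is \emph{special} if, for $m$-almost every $x_0$, we have $\chi_2\le0$ and $E^u$ is the same for almost all pasts of $x_0$.
\end{definition}

\begin{theoremmain}\label{Tcrit}
Let $A$ be arbitrary and suppose that $F$ is not special. The following are equivalent.
\begin{enumerate}
\item $L$ has a spectral gap.
\item $F$ is exponentially mixing.
\item Every iterate of $F$ is ergodic, and $F$ has no neutral measure.
\end{enumerate}
\end{theoremmain}

\begin{remark}
If $A$ has an eigenvalue $\pm1$, the linear map is not ergodic. So Theorem~\ref{Texp} has no analogue in these classes. A circle extension of an expanding circle map is special exactly when its rotation function is an essential coboundary, by the argument in the last section of \cite{CH}.
\end{remark}

\begin{remark}
Equation \eqref{cob} says that $F$ is semiconjugate to $A$ by a map of $\TT^2$ homotopic to the identity. It is destroyed by arbitrarily small perturbations. Indeed, let $\varphi$ be an area-preserving diffeomorphism supported in a small disc on which $F$ is injective, and suppose that $F$ and $F\circ\varphi$ have solutions $u$ and $u'$. Every point has a past that avoids the disc at all negative times. Along it $(u-u')(x_0)=\mu^n(u-u')(x_{-n})\to0$. Hence $u=u'$, and $\varphi$ must preserve the non-constant function $\ell+u$.

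We obtain no rate of mixing for special maps, or when \eqref{cob} holds. For partially hyperbolic maps the latter case is known to be rigid \cite{GX}.
\end{remark}

\begin{remark}\label{Rsob}
One cannot take $\CH=H^s$ in general. Let $I$ be a short horizontal segment, and let $I_1,\dots,I_d\subset I$ be disjoint closed segments of length $|I|/2d$. There is an area-preserving diffeomorphism $\varphi$, isotopic to the identity, such that $F=A\circ\varphi$ maps each $I_i$ onto $I$ and is affine near $I_i$, with linear part $\mathrm{diag}(2d,\pm\frac12)$. Then $F^{-1}I\subset I$, and by Lemma~\ref{Less} the essential spectral radius of $L$ on $H^s$ is at least $2^s$.
\end{remark}

\section{Pesin Theory and Symbols: Preliminaries}

We fix $\Lambda>1$ such that $\|DF\|\le\Lambda$ and $\|(DF)^{-1}\|\le\Lambda$ everywhere.

\subsection{Pasts and deck transformations}

Let $\Omega=\varprojlim\ZZ^2/A^n\ZZ^2$. For $\om\in\Omega$ choose representatives $\om_n\in\ZZ^2$ and put
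\[
G^n_\om(z)=\tF^{-n}(z+\om_n),\qquad z\in\RR^2.
\]
As $\om$ varies, the sequences $x_{-n}=G^n_\om(z)\bmod\ZZ^2$ run through the pasts of $z$. The law $\PP_z$ of the backward chain gives the $n$-th cylinder around $\om$ the mass $|\det DG^n_\om(z)|$. We write $\EE_z$ for its expectation.

The natural extension is the quotient of $\RR^2\times\Omega$ by $(z,\om)\sim(z+k,\om-k)$, $k\in\ZZ^2$. We denote its shift by $\hF$ and the lift of an invariant measure $\nu$ by $\hat\nu$. When integrating we take $z\in[0,1)^2$. An invariant measure is stationary exactly when $d\hat\nu=d\PP_z(\om)\,d\nu(z)$, and this property passes to almost every ergodic component. A past or a future is \emph{generic} for $\nu$ if its empirical measures converge to $\nu$.

For $v=A^{-n}k$ with $k\in\ZZ^2$, let $\gamma_v(z)=\tF^{-n}(\tF^nz+k)$. These diffeomorphisms form a countable group $\Gamma$, which contains the integer translations. If $\nu$ is stationary and $\nu(B)=0$, then $\int L^n1_B\,d\nu=0$, so $\nu(F^{-n}F^nB)=0$. Thus $\Gamma$ preserves the $\nu$-null sets.

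\subsection{Invariant manifolds}

The \emph{leaf} $W(z,\om)$ is the set of $y\in\RR^2$ such that $|G^n_\om y-G^n_\om z|\to0$ exponentially. We also view it in the natural extension, as $W(z,\om)\times\{\om\}$. The following is Pesin and Ledrappier--Young theory \cite{PS,LY} in its version for endomorphisms \cite{Li,QZ,QXZ}.

\begin{theorem}\label{Tpesin}
Let $\nu$ be an invariant probability measure.

{\rm(a)} Almost every leaf is a connected open set if $\chi_2>0$, and a smooth immersed curve tangent to $E^u$ if $\chi_2\le0$. There is a measurable partition $\xi$ of the natural extension into subsets of leaves such that $\hF^{-1}\xi$ refines $\xi$, and every compact part of almost every leaf lies in one atom of $\hF^n\xi$ for large $n$. If $\nu$ is ergodic, then $H(\hF^{-1}\xi\,|\,\xi)$ equals the entropy $h(\nu)$.

{\rm(b)} We have $h(\nu)\le\int(\chi_1+\max(\chi_2,0))\,d\nu$. Equality, called the \emph{entropy formula}, holds for $m$ and for almost all of its ergodic components. When it holds, the conditional measures of $\hat\nu$ on the atoms of $\hF^n\xi$ have positive continuous densities with respect to leaf volume.

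{\rm(c)} There is a set of full $\nu$-measure of \emph{regular} points with the following property. Suppose that a $C^1$ curve contains a set of positive length of regular points with $\chi_2<0$, at which it is transverse to the stable direction $E^s$. Then the stable manifolds of these points fill a set of positive area.
\end{theorem}

\begin{lemma}\label{Ldist}
If $\PP_z(K)>0$ and $y\in W(z,\om)$ for all $\om\in K$, then $\PP_y(K)>0$. If $m$ is ergodic, then an ergodic stationary measure with $\chi_2>0$ equals $m$.
\end{lemma}

\begin{proof}
Pass to a compact subset of $K$ of positive measure on which $\sum_n|G^n_\om y-G^n_\om z|$ is bounded. The cylinders that meet it have comparable masses for $\PP_y$ and $\PP_z$. This proves the first claim.

If $\chi_2(\nu)>0$ and $z$ is typical for $\nu$, then some ball lies in $W(z,\om)$ for a set of $\nu$-generic pasts of positive probability. So every point of the ball has a $\nu$-generic past with positive probability, and $\nu=m$.
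\end{proof}

The next argument goes back to Furstenberg.

\begin{lemma}\label{Latom}
Suppose that $m$ is ergodic, $\chi_2(m)\le0$, and $F$ is not special. Then for $m$-almost every $x$ the law of $E^u$ under $\PP_x$ has no atoms.
\end{lemma}

\begin{proof}
Let $\pi(x)$ be the largest mass of an atom. Since
\[
\PP_x(E^u=e)=\sum_{Fy=x}J(y)^{-1}\,\PP_y\big(E^u=(D_yF)^{-1}e\big),
\]
we have $\pi\le L\pi$. By ergodicity $\pi$ is constant almost everywhere. So if $e$ has mass $\pi$ at a typical point, all its pullbacks have mass $\pi$, that is, $\PP_x(E^u=e\,|\,x_{-1},\dots,x_{-n})=\pi$ for all $n$. L\'evy's zero-one law gives $\pi\in\{0,1\}$, and $\pi=1$ means that $F$ is special.
\end{proof}

\subsection{The essential norm on Sobolev spaces}

For a covector $\zeta$ at $x_0$ put $\zeta_n=(D_{x_{-n}}F^n)^t\zeta$. We give $H^s$ the norm $\|\langle\nabla\rangle^su\|_{L^2}$, where $\langle\nabla\rangle=(1-\Delta)^{1/2}$. The following computation is the one used in \cite{Fa,CH,Ts}.

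\begin{lemma}\label{Less}
For a smooth complex function $\varphi$, the essential norm of $u\mapsto\varphi L^nu$ on $H^s$ equals
\[
\sup_{x,\ |\zeta|=1}|\varphi(x)|\,\big(\EE_x|\zeta_n|^{-2s}\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
The adjoint of $L^n$ on $L^2$ is $Uv=v\circ F^n$. Since $F^n$ is a covering, $L^n\langle\nabla\rangle^{-2s}U$ is a pseudo-differential operator, because pairs of distinct inverse branches contribute smooth kernels. Its principal symbol is a constant multiple of $\EE_x|\zeta_n|^{-2s}$. So for $B=\langle\nabla\rangle^s\varphi L^n\langle\nabla\rangle^{-s}$, the operator $BB^*$ has order $0$ and principal symbol $|\varphi(x)|^2\,\EE_x|\zeta_n|^{-2s}$ on unit covectors. The essential norm of such an operator is the supremum of the modulus of its principal symbol.
\end{proof}

\section{Spectral Gap by Interpolation: Proof of the Theorems}

\subsection{Two propositions}

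The theorems follow from the next two statements.

\begin{prop}\label{Pld}
Suppose that $F$ is not special and satisfies condition {\rm(3)} of Theorem~\ref{Tcrit}. For every continuous $\phi:\TT^2\to\RR$ and every $a>0$ there are $C,c>0$ such that
\[
m\Big\{\Big|\frac1n\sum_{j<n}\phi\circ F^j-\int\phi\,dm\Big|>a\Big\}\le Ce^{-cn}\qquad(n\ge1).
\]
\end{prop}

\begin{prop}\label{Ptop}
Suppose that $A$ is expanding, or that $A$ is a saddle and $\tau$ is not a twisted coboundary. Then $F$ is not special and satisfies condition {\rm(3)} of Theorem~\ref{Tcrit}.
\end{prop}

Theorems~\ref{Texp} and~\ref{Tsad} are immediate from Proposition~\ref{Ptop} and Theorem~\ref{Tcrit}.

The hypotheses of Proposition~\ref{Pld} pass to every iterate $F^N$. To see this, let $\nu$ be ergodic and stationary for $F^N$, with $\chi_2=0$. The average of the measures $(L^*)^j\nu=F_*^{N-j}\nu$, $0\le j<N$, is ergodic and stationary for $F$ and has $\chi_2=0$. Hence it is $m$. Then $\nu\ll m$, and $\nu=m$ because $F^N$ is ergodic.

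\subsection{Proof of Theorem~\ref{Tcrit}: (3) implies (1)}

\emph{Step 1: an analytic family.} The function $a_n(x)=\min_{|\zeta|=1}\EE_x\log|\zeta_n|$ is continuous. We claim that $\int a_N\,dm>0$ for some $N$.

If $\chi_2(m)>0$, this follows from $|\zeta_n|\ge\|DG^n_\om(x)\|^{-1}$. Otherwise let $v$ be a unit vector in $E^u$. Then
\[
|\zeta_n|\ge\max\big(\Lambda^{-n},\ |\zeta(v)|/|DG^n_\om(x)v|\big).
\]
By Lemma~\ref{Latom}, $\sup_\zeta\PP_x(|\zeta(v)|<t)\to0$ as $t\to0$, for almost every $x$. Hence $\liminf a_n/n\ge\chi_1$ almost everywhere, and Fatou's lemma proves the claim.

Choose a smooth function $\phi<a_N$ with $\int\phi\,dm=4c_1>0$, and put
\[
\CL_zu=e^{z\phi}L^Nu\qquad(z\in\mathbb C).
\]
We have $e^{2s\phi(x)}\EE_x|\zeta_N|^{-2s}\le1+2s(\phi-a_N)(x)+O(s^2)$. So, after decreasing the given $s\in(0,1)$, Lemma~\ref{Less} shows that
\begin{equation}\label{right}
\text{$\CL_z$ has essential norm at most $1$ on $X_1:=H^s$ when $\Re z=s$.}
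\end{equation}

\emph{Step 2: the weight.} Let $S_n=\sum_{k=1}^n(\phi\circ F^{Nk}-c_1)$. By Proposition~\ref{Pld} for $F^N$, the set $\{S_n<c_1n\}$ has exponentially small measure. Also $|S_n|\le Cn$. So $\int e^{-t_0S_n}dm$ decays exponentially for some small $t_0>0$. Fix $t\in(0,1)$ such that $q=t_0/2t>1/s$. Then
\[
V=\sum_{n\ge0}e^{-2tS_n}\in L^q,\qquad V\ge1,\qquad (e^{-2t\phi}V)\circ F^N\le e^{-2tc_1}V.
\]
Let $X_0=L^2(Vm)$. Since $|L^Nu|^2\le L^N|u|^2$, for $\Re z=-t$ we get
\begin{equation}\label{left}
\|\CL_zu\|_{X_0}^2\le\int|u|^2\,(e^{-2t\phi}V)\circ F^N\,dm\le e^{-2tc_1}\|u\|^2_{X_0}.
\end{equation}

\emph{Step 3: interpolation.} As $q>1/s$, the space $H^s$ embeds compactly in $L^{2q/(q-1)}$, hence compactly and densely in $X_0$. So $X_0$ has an orthonormal basis $(f_i)$ which is also an orthogonal basis of $X_1$. The interpolation space $X_\beta$ has the norm
\[
\Big\|\sum u_if_i\Big\|_{X_\beta}^2=\sum\|f_i\|_{X_1}^{2\beta}|u_i|^2.
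\]
We take $\beta=t/(s+t)$. The operator $L^N$ is bounded on $X_0$ and on $X_1$, hence on $X_\beta$. The projection $\Pi_K$ onto the span of $f_1,\dots,f_K$ is orthogonal in all three spaces.

Fix $n$ and consider $T(z)=e^{z^2}\CL_z^n(1-\Pi_K)$ on the strip $-t\le\Re z\le s$. On the left edge $\|T(z)\|_{X_0}\le3e^{-tc_1n}$, by \eqref{left}. On the right edge \eqref{right} gives
\[
\limsup_{K\to\infty}\|\CL^n_z(1-\Pi_K)\|_{X_1}\le1.
\]
This is uniform on compact sets, because $z\mapsto\CL_z$ is norm continuous. Moreover $\|\CL^n_z\|_{X_1}$ grows at most polynomially in $\Im z$. So for large $K$ we have $\|T(z)\|_{X_1}\le3$ on the whole right edge. Stein's interpolation theorem at $z=0$ yields
\[
\|L^{Nn}(1-\Pi_K)\|_{X_\beta}\le3e^{-(1-\beta)tc_1n}.
\]
This is less than $1$ for large $n$. Hence $L^N$ has essential spectral radius less than $1$ on $X_\beta$.

\emph{Step 4: the unit circle.} Since $X_\beta\subset L^2$ and $L$ is a contraction of $L^2$, there are no eigenvalues outside the unit circle and no Jordan blocks on it. If $v\in L^2\setminus\{0\}$ and $v\circ F^N=\alpha v$, then $u\mapsto\int uv\,dm$ is an eigenvector of the transpose of $L^N|X_\beta$. So the group of eigenvalues of the ergodic map $F^N$ is finite. It is trivial, because all iterates are ergodic. An eigenfunction of $L^N$ with eigenvalue of modulus one is also an eigenfunction of $F^N$, hence constant.

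It follows that $L^{Nn}$ converges exponentially fast, in operator norm on $X_\beta$, to $u\mapsto\int u\,dm$. The same is then true of $L^n$ on the Hilbert space $\CH$ of those $u\in L^2$ for which $\|u\|_\CH^2=\sum_{j<N}\|L^ju\|^2_{X_\beta}$ is finite. \qed

\subsection{Proof of Theorem~\ref{Tcrit}: the other implications}

We have seen that (1) implies (2). Assume (2). All iterates are mixing, hence ergodic. Suppose that $\nu$ is neutral, and take a smooth $u$ with $\int u\,dm=0$ and $\int u\,d\nu=1$.

Fix $\ve>0$ and a point $z$ typical for $\nu$, and let $B_n=B(z,e^{-\ve n})$. The inverse branches have no positive exponent. So for any $\ve'>0$, along a typical past they expand by at most $e^{\ve'}$ per step, in Lyapunov charts whose size and distortion change at rate at most $\ve'$. Hence for $\PP_z$-almost every $\om$ and large $n$, all the sets $G^j_\om B_n$ with $j\le2n$ have diameter at most $e^{-\ve n/2}$.

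On such a branch $|\det DG^j_\om|$ is constant on $B_n$ up to a factor $1+o(1)$. These branches therefore have $\PP_y$-probability $1-o(1)$, uniformly in $y\in B_n$. As almost every past of $z$ is generic for $\nu$,
\[
\frac1n\sum_{n\le j<2n}L^ju\to1\qquad\text{uniformly on }B_n.
\]
Integrate against a probability density $v_n$ supported in $B_n$, with $\|v_n\|_{C^1}\le Ce^{3\ve n}$. By (2) the result is $O(\rho^ne^{3\ve n})$, which is a contradiction for small $\ve$. \qed

\section{Large Deviations: Proof of Proposition~\ref{Pld}}

We condition area on an event of subexponentially small measure, and follow the pieces into which the dynamics cuts it. In the limit a piece has rank $0$, $1$ or $2$. Pieces of positive rank only see the measure $m$. The main point is to exclude rank $0$.

\subsection{Patches}

Fix $0<\delta<c_0/4$. If $\chi_2(m)>0$, require also that $\delta<\chi_2(m)/2$. Fix an integer $r\ge3$ with $5\log\Lambda/(r-1)<\delta/2$. Let $g=F^p$, where $p$ will be large; we use the same letter for its lift. Let $Q=[0,1]^2$.

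An \emph{$\ve$-patch} is a $C^r$ embedding $\sigma:Q\to\RR^2$ such that $\log|\det D\sigma|$ is $1$-Lipschitz and
\[
|\sigma|:=\sup\|D\sigma\|\le\ve,\qquad\|D^k\sigma\|\le|\sigma|/10\quad(2\le k\le r).
\]
A patch may be arbitrarily small or arbitrarily thin. The next lemma is proved in Section~7.

\begin{lemma}\label{Lpatch}
There is $C$, depending only on $r$, with the following property. For every $p$ there is $\ve\in(0,1)$ such that each $\ve$-patch $\sigma$ admits countably many embeddings $\theta_i:Q\to Q$, whose images partition $Q$ up to a null set, and numbers $R_i\ge0$, such that:

{\rm(a)} $g\sigma\theta_i$ is an $\ve$-patch, $\|D\theta_i\|\le\frac12$, and $\log|\det D\theta_i|$ is $\frac12$-Lipschitz;

{\rm(b)} if $s_1,s_2$ are the singular values of $D(g\sigma)$ at $\theta_i(q)$, then
\[
-\log|\det D\theta_i(q)|\le R_i+\log^+(s_1/\ve)+\log^+(s_2/\ve);
\]

{\rm(c)} for $u\ge0$, the sets $\theta_i(Q)$ with $R_i>\frac{5p\log\Lambda}{r-1}+u$ have total area at most $Ce^{-u/C}$.
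\end{lemma}

Tile $[0,1]^2$ by squares with side in $[\ve/2,\ve]$, viewed as affine patches, and apply the lemma repeatedly. We get increasing countable partitions $\CC_k$ of $(\TT^2,m)$. For almost every $x$, the image under $g^k$ of its atom in $\CC_k$ is parametrized by a patch $\sigma_k$, and $\sigma_{k+1}=g\sigma_k\theta$ for one of the maps $\theta$ of the lemma. Let $R_k$ be the number attached to this $\theta$. Define
\[
x_k=g^kx=\sigma_k(q_k),\quad M_k=D\sigma_k(q_k),\quad B_k=D\theta(q_{k+1}),\quad\kappa_k=-\log|\det B_k|.
\]
Then $0\le\kappa_k\le R_k+2p\log\Lambda$, and
\begin{equation}\label{rec}
M_{k+1}=Dg(x_k)M_kB_k,\qquad\|M_k\|\le\ve,\qquad\|B_k\|\le\tfrac12,\qquad\|B_k^{-1}\|\le e^{\kappa_k}.
\end{equation}
Taking determinants, we obtain
\begin{equation}\label{area}
\sum_{i<k}\big(\log J_p(x_i)-\kappa_i\big)=\log\frac{|\det M_k|}{|\det M_0|}\le2.
\end{equation}

By (a), the law of $q_k$ under $m$, given $\CC_k$, has a density whose logarithm is $1$-Lipschitz. This density is at most $5$. So by (c), $R_k$ has uniform exponential tails given $\CC_k$. We fix $p$ so large that its conditional mean is at most $\delta p$. If $\chi_2(m)>0$, we also require
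\begin{equation}\label{conorm}
\int\log\|(Dg)^{-1}\|^{-1}dm\ge\delta p.
\end{equation}

\subsection{A limit process}

Suppose that the proposition fails. Then there are a continuous function $\varphi$, a number $a>0$ and, along a sequence $n\to\infty$, sets of measure $e^{-o(n)}$ on which
\[
\frac1n\sum_{k<n}\varphi(x_k)\ge\int\varphi\,dm+a.
\]
Here $\varphi=\pm\frac1p\sum_{j<p}\phi\circ F^j$. Let $m_n$ be the normalized restrictions of $m$ to these sets. Their relative entropy $H(m_n\|m)$ is $o(n)$.

Put $c=c_0p/4$ and $Y_k=\sum_{i<k}(\kappa_i-c)$. Call $k\in[0,n]$ a \emph{record} if $Y_i\ge Y_k$ for all $i\in[k,n]$. The records cut $[0,n)$ into intervals $[b,b')$, which we call \emph{gaps}. The sum of $\kappa_i-c$ over a gap is non-negative, except that it is only at least $-2$ for the first gap, by \eqref{area}.

Let $b(k)$ be the right end of the gap containing $k$. If $k$ is not a record, then $b(k)$ is the first minimizer of $Y$ on $[k,n]$, so
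\begin{equation}\label{sun}
\sum_{k\le i<b(k)}\kappa_i\le c\,(b(k)-k).
\end{equation}
Let $e_k$ be a least expanded direction of $Dg^{b(k)-k}(x_k)$, chosen as a Borel function of this matrix.

Choose $x$ with law $m_n$, choose a time uniformly in $[0,n)$, and move the origin of time there. Consider the sequence formed by $x_k$, $\sigma_k\bmod\ZZ^2$, $q_k$, $B_k$, $R_k$, $\kappa_k$, $e_k$ and the indicators of the records, with the $C^1$ topology on the patches. These laws are tight, by part (a) of the next lemma. Let $\bP$ be a limit law. It is shift invariant, and \eqref{rec} and Lemma~\ref{Lpatch}(b) hold for it almost surely.

Since $\bE\varphi(x_0)\ge\int\varphi\,dm+a$, we reach a contradiction once we show that $x_0$ has law $m$.

Let $N_T$ be the event that $0$ lies in a gap longer than $T$. It depends on finitely many indicators. By stationarity, $N_T$ decreases almost surely to the invariant event $N$ that there are no records.

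\begin{lemma}\label{Llimit}
{\rm(a)} The variables $R_0$ and $\kappa_0$ are uniformly integrable along the sequence. Under $\bP$, the Birkhoff average of $(R_k)$ is almost surely at most $\delta p$.

{\rm(b)} Given $\sigma_0$, the law of $q_0$ has density at most $5$.

{\rm(c)} The law of $x_0$ is stationary for $g$.

{\rm(d)} Given the event $N$ and the pair $(x_0,e_0)$, the past of $x_0$ has law $\PP_{x_0}$.
\end{lemma}

\begin{proof}
Fix $i\ge1$. Compare the conditional laws of $\CC_{k+i}$ given $\CC_k$ under $m_n$ and under $m$. By the chain rule, their mean relative entropies, summed over $k$, are at most $iH(m_n\|m)=o(n)$. By Pinsker's inequality these laws are, on average, $o(1)$-close in total variation.

For (a), use the inequality $\int Y\,d\pi'\le H(\pi'\|\pi)+\log\int e^Yd\pi$ for these laws, with $i=1$ and $Y=(R_k-u)^+/2C$. It gives uniform integrability. Consequently $\bE(R_0\,|\,R_{-1},R_{-2},\dots)\le\delta p$. The Birkhoff average is measurable with respect to $R_{-1},R_{-2},\dots$, so it obeys the same bound.

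For (b), the atom of $\CC_{k+i}$ determines $q_k$ up to $2^{1-i}$. Let $n\to\infty$ and then $i\to\infty$.

For (c), apply the chain rule in the other direction, to the laws of $x_{k-i}$ given $x_k$. Under $m$ these are given by the backward chain.

For (d), condition $m_n$ also on the list of all gaps longer than $T$. This list takes at most $\exp(Cn\log T/T)$ values, so conditioning adds at most $Cn\log T/T$ to the mean relative entropy. The list determines whether $k$ lies in a long gap, and in that case it determines $e_k$ as a function of $x_k$. Hence, for continuous $\Phi$ and $u$ bounded by $1$,
\[
\Big|\bE\Big[1_{N_T}\Phi(x_0,e_0)\big(u(x_{-i})-L^{pi}u(x_0)\big)\Big]\Big|\le C\sqrt{i\log T/T}.
\]
Let $T\to\infty$.
\end{proof}

By \eqref{rec}, the rank of $M_k$ does not depend on $k$. Let $Z_0,Z_1,Z_2$ be the invariant events on which it is $0$, $1$, $2$.

\begin{lemma}\label{Lrank}
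Given any invariant event $Z\subset Z_1\cup Z_2$ of positive probability, $x_0$ has law $m$. If $\chi_2(m)\le0$, then almost surely on $Z$ the image of $M_0$ is $E^u$.
\end{lemma}

\begin{proof}
By \eqref{rec}, $\|Dg^i(x_{-i})^{-1}M_0\|\le2^{-i}$. So on $Z$, wherever $\chi_2\le0$, the image of $M_0$ is the line $E^u$.

By Lemma~\ref{Llimit}(c), the future of $x_0$ is almost surely generic for an ergodic stationary measure of $g$. If this measure has $\chi_2\ge0$, it is $m$, by Lemma~\ref{Ldist} and the absence of neutral measures.

Let $Y$ be the set of regular points with $\chi_2<0$ whose future is not generic for $m$, and suppose that $\bP(Z\cap\{x_0\in Y\})>0$. On this event the image of $M_0$ is transverse to $E^s(x_0)$. By Lemma~\ref{Llimit}(b), there is then a $C^1$ map $\sigma$ such that $\sigma(q)\in Y$ and $\operatorname{Im}D\sigma(q)\not\subset E^s$ for a set of $q$ of positive area. By Fubini's theorem, the restriction of $\sigma$ to some horizontal or vertical segment is a curve as in Theorem~\ref{Tpesin}(c). So a set of positive area consists of points that are not generic for $m$. This contradicts ergodicity.

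Thus, given $Z$, the law of $x_0$ is invariant and is carried by points generic for $m$. It equals $m$.
\end{proof}

It remains to prove that $\bP(Z_0)=0$. By Lemma~\ref{Lpatch}(b),
\begin{equation}\label{kappa}
\kappa_0\le R_0\ \text{ on }Z_0,\qquad\kappa_0\le R_0+\log\|Dg(x_0)\|\ \text{ on }Z_1.
\end{equation}

\subsection{The case $\chi_2(m)>0$}

Here the area of a patch cannot decrease on average. Let $\Delta=\log J_p(x_0)-\kappa_0$. By \eqref{area}, $\bE\Delta\le0$.

On $Z_2$, the integrable function $\Delta=\log|\det M_1|-\log|\det M_0|$ is a coboundary, so $\bE[\Delta;Z_2]=0$. On $Z_1$, \eqref{kappa} gives
\[
\Delta\ge\log\|Dg(x_0)^{-1}\|^{-1}-R_0.
\]
So $\bE[\Delta;Z_1]\ge0$, by \eqref{conorm} and Lemmas~\ref{Llimit}(a) and~\ref{Lrank}. Finally $\bE[\Delta;Z_0]\ge(c_0-\delta)p\,\bP(Z_0)$. Hence $\bP(Z_0)=0$.

\subsection{The case $\chi_2(m)\le0$}

Here we show that rank $0$ would force the unstable direction to be determined by the future.

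Outside $N$ there is a record, and the partial sums of $\kappa_i-c$ that start from it are non-negative. So the Birkhoff average of $(\kappa_k)$ is at least $c$ outside $N$. On $Z_0$ it is at most $\delta p<c$. Hence $Z_0\subset N$ almost surely.

Summing over the gaps longer than $T$ gives $\bE[\kappa_0-c;N_T]\ge0$, and therefore $\bE[\kappa_0-c;N]\ge0$. Suppose that $\bP(Z_0)>0$. Then $\bE[\kappa_0-c;Z_0]<0$, so the invariant event $Z=N\setminus Z_0$ has positive probability.

We claim that the image of $M_0$ lies in $e_0$ on $N$. Before passing to the limit, let $k$ be a time that is not a record, and put $T=b(k)-k$. By \eqref{rec} and \eqref{sun},
\[
\|Dg^T(x_k)M_k\|\le e^{cT},\qquad\text{while}\qquad\|Dg^T(x_k)\|\ge J_{pT}(x_k)^{1/2}\ge e^{2cT}.
\]
So for a unit vector $v$, the component of $M_kv$ orthogonal to $e_k$ is at most $e^{-cT}$. The claim follows in the limit.

By Lemma~\ref{Lrank}, on $Z$ the point $x_0$ has law $m$, and $E^u=e_0$. Let $X$ be the set of points $x$ at which the law of $E^u$ under $\PP_x$ is well defined and has no atoms. By Lemma~\ref{Latom}, $m(X)=1$. Using Lemma~\ref{Llimit}(d), we get
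\[
\bP(Z)\le\bP(N,\ x_0\in X,\ E^u=e_0)=\bE\big[1_N1_X(x_0)\,\PP_{x_0}(E^u=e_0)\big]=0.
\]
This contradiction shows that $\bP(Z_0)=0$, and Proposition~\ref{Pld} is proved. \qed

\section{Crossings of Leaves: Proof of Proposition~\ref{Ptop}}

In this section $F$ satisfies the hypothesis of Proposition~\ref{Ptop}.

\subsection{Two lemmas and the proof of the proposition}

\begin{lemma}\label{Lcross}
Let $\nu$ be an ergodic stationary measure. Then $\hat\nu$-almost every leaf $W$ contains a smooth compact arc $b$ such that $\hat m$-almost every leaf meets $\gamma b$ for some $\gamma\in\Gamma$. If $W$ is open, small translates of $b$ have the same property.
\end{lemma}

\begin{lemma}\label{Lflux}
Let $b\subset\RR^2$ be a smooth compact arc. Let $\mathcal N\subset b\times\Omega$ be a null set for the measure $d\PP_y(\om)\,dy$, where $dy$ is length. Then for $\hat m$-almost every $(z,\om)$ with $\chi_2\le0$, the leaf $W(z,\om)$ is transverse to $b$, and $(y,\om)\notin\mathcal N$ for every $y\in W(z,\om)\cap b$.
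\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Ptop}]
Let $\nu$ be an ergodic stationary measure that satisfies the entropy formula. We show that $\nu=m$.

Let $X$ be the set of $y$ such that, for every $\gamma\in\Gamma$, almost every past of $\gamma y$ is generic for $\nu$. It is $\Gamma$-invariant and has full $\nu$-measure. By Theorem~\ref{Tpesin}(b), and Fubini's theorem if the leaves are open, we can choose $b$ in Lemma~\ref{Lcross} so that length-almost every point of $b$ lies in $X$. The same is then true of each $\gamma b$.

Genericity of the past is constant along a leaf. Apply Lemma~\ref{Lflux} to each $\gamma b$, with $\mathcal N$ the set of pairs whose past is not generic for $\nu$. Together with Lemma~\ref{Lcross}, it shows that $\hat m$-almost every $(z,\om)$ with $\chi_2\le0$ has a $\nu$-generic past.

Almost every open leaf contains a point $y$ of a fixed countable dense subset of $X\cap\bigcup_\gamma\gamma b$. By Lemma~\ref{Ldist}, for each $z$ and each such $y$, the non-generic pasts $\om$ with $y\in W(z,\om)$ form a $\PP_z$-null set. So $\hat m$-almost every past is generic for $\nu$, and $\nu=m$.

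Taking for $\nu$ a typical ergodic component of $m$, we see that $m$ is ergodic. The iterates of $F$ satisfy the same hypothesis (see Section~\ref{Sproof} for the saddle case), so they are ergodic too. A neutral measure $\nu$ would satisfy
\[
h(\nu)\ge H(x_{-1}\,|\,x_0)=\int\log J\,d\nu=\chi_1(\nu).
\]
So it would satisfy the entropy formula and be equal to $m$, which is excluded by definition.

Finally, suppose that $F$ is special, with $E^u=E(x_0)$. The line field $E$ is invariant under $DF$, hence under $\Gamma$, almost everywhere. Take $\nu=m$. A typical leaf is tangent to $E$ at almost all of its points. So we may choose $b$ such that, for every $\gamma$, the direction $E^u(y,\om)$ is tangent to $\gamma b$ for almost every $(y,\om)\in\gamma b\times\Omega$. By Lemma~\ref{Lflux}, almost no leaf meets $\gamma b$. This contradicts Lemma~\ref{Lcross}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lflux}]
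Fix $n$ and $K$. Call a point of a leaf \emph{good} if the arc extending a length $1/K$ on both sides of it lies in one atom of $\hF^n\xi$, has curvature at most $K$, and carries a conditional density at least $1/K$. By Theorem~\ref{Tpesin}, any given point of a typical leaf lies in the same atom as $(z,\om)$, and is good, once $n$ and then $K$ are large. So it suffices to show that almost no atom of $\hF^n\xi$ contains a good point that lies in $\mathcal N$ or is a tangency with $b$.

Let $U\subset\Omega$ be a cylinder, let $y\in b$, and let $t$ be small, depending on $U$ and $K$. An atom with a good point in $B(y,t)\times U$ gives mass at least $t/K$ to $B(y,2t)\times U$. The latter set has $\hat m$-measure at most $Ct^2\PP_y(U)$. So these atoms have total measure at most $CKt\,\PP_y(U)$. Covering $\mathcal N$ by products of short arcs and cylinders of small total measure proves the first assertion.

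An atom that is tangent to $b$ at a good point of $B(y,t)$ gives mass at least $t/K$ to the part of $B(y,2t)$ within $C_Kt^2$ of the tangent line to $b$ at $y$. So these atoms have measure $O(t^2)$. Since $O(1/t)$ such balls cover $b$, the second assertion follows.
\end{proof}

\subsection{Sublemmas}

We use Franks' semiconjugacy \cite{Fr}. If $A$ is expanding, let $\eta=\lim A^{-n}\tF^n:\RR^2\to\RR^2$. The limit is uniform, $\eta-\mathrm{id}$ is periodic, $\eta\tF=A\eta$, and $\eta\gamma_v=\eta+v$. If $A$ is a saddle, take a linear form $\ell'\ne0$ with $\ell'A=\lambda\ell'$, and let $\eta=\lim\lambda^{-n}\ell'\tF^n:\RR^2\to\RR$. Then $\eta-\ell'$ is periodic and $\eta\tF=\lambda\eta$.

A \emph{hyperplane} means a line in the first case and a point in the second. We evaluate $\eta$ on the torus through the fundamental domain $[0,1)^2$.

\begin{sublemma}\label{Snc}
There are $C,a>0$ such that $\nu\{\operatorname{dist}(\eta,H)\le t\}\le Ct^a$ for every stationary measure $\nu$, every hyperplane $H$ and every $t>0$.
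\end{sublemma}

\begin{proof}
It suffices to find $\rho<1$ such that $\PP_x(\operatorname{dist}(\eta(x_{-n}),H)\le\rho^n)$ is exponentially small, uniformly in $x$ and $H$.

Let $A$ be a saddle. The preimages of $x$ are points $\tF^{-n}(x+k)$ with $|k|\le C\Lambda^n$, and there $\eta=\lambda^{-n}(\eta(x)+\ell'(k))$. The slope of $\ker\ell'$ is a quadratic irrational, so $|\ell'(k)|\ge1/(C|k|)$ for $k\neq0$. Hence, for small $\rho$ and large $n$, at most one preimage qualifies. Its probability is at most $e^{-c_0n}$.

Let $A$ be expanding, and take $\rho<1/d$. Fix a disc containing $\eta([0,1]^2)$, and let $K$ be the convex set of its points within $\rho^n$ of $H$. Given $x_{-j}$, the point $\eta(x_{-n})$ lies in the lattice coset $A^{j-n}(\eta(x_{-j})+\ZZ^2)$. Let $K_j$ be the intersection of this coset with $K$.

Three non-collinear points of $K_0$ would span an area at least $d^{-n}/2$. So for large $n$ the set $K_0$ is collinear, and each $K_j$ is an arithmetic progression. Also $\#K_0\le C\|A^n\|\le Cd^{(1-a')n}$ for some $a'>0$, because both eigenvalues have modulus greater than $1$.

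The next jump of the chain selects one of $d$ subcosets. Call the step \emph{full} if $K_j$ meets all of them. In that case $K_{j+1}$ consists of every $d$-th term of $K_j$, so $\#K_{j+1}-1\le(\#K_j-1)/d$. There are thus at most $(1-a')n+C$ full steps. At any other step $K_{j+1}$ is empty with conditional probability at least $\min(1/J)$. Hence $K_n\ne\emptyset$ with probability at most $C(1-\min(1/J))^{a'n}$.
\end{proof}

\begin{sublemma}\label{Sleaf}
Let $\nu$ be an ergodic stationary measure and $W$ a $\hat\nu$-typical leaf. If $A$ is expanding, $\eta(W)$ is not contained in a line. If $A$ is a saddle, $\eta(W)=\RR$.
\end{sublemma}

\begin{proof}
For a finite partition $\CP$ write $\CP^n=\bigvee_{0\le j<n}\hF^{-j}\CP$. We first show that the mutual information $I(\CP^n;\xi)$ is $o(n)$. Given $\ve>0$, choose a finite $\CQ\ge\CP$ with $H(\hF^{-1}\xi\,|\,\xi\vee\CQ)<\ve$. Then $H(\hF^{-n}\xi\,|\,\xi\vee\CQ^n)\le n\ve$. By Theorem~\ref{Tpesin}(a),
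\[
H(\CQ^n\,|\,\xi)\ge H(\hF^{-n}\xi\,|\,\xi)-n\ve=n(h(\nu)-\ve).
\]
Since $H(\CQ^n)\le nh(\nu)+o(n)$, we get $I(\CP^n;\xi)\le I(\CQ^n;\xi)\le\ve n+o(n)$.

Now let $\CP$ be a partition of $[0,1)^2$ into small squares. If $z,z'$ lie in one atom of $\CP^n$, their orbits under $\tF$ stay close for $n$ steps, so $|\eta(z)-\eta(z')|$ is exponentially small. By Sublemma~\ref{Snc}, the atoms of $\CP^n$ that meet $\eta^{-1}H$ have total measure at most $Ce^{-a''n}$, where $a''>0$ does not depend on $H$.

Suppose that a conditional measure of $\xi$ gives mass $\pi$ to some $\eta^{-1}H$. Then its relative entropy with respect to $\hat\nu$ on $\CP^n$ is at least $\pi a''n-C$. The mean of these relative entropies is $I(\CP^n;\xi)$. By Fatou's lemma, almost every conditional measure vanishes on all sets $\eta^{-1}H$. Passing between a leaf in the plane and the fundamental domain involves only countably many translations. The expanding case follows.

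In the saddle case, the function $\sup_{W(z,\om)}\eta-\eta(z)$ is multiplied by $\lambda^2$ under $\hF^2$. By recurrence it is almost surely $0$ or $\infty$. The points where it is $0$ form a null set, by the previous paragraph. The infimum is treated in the same way.
\end{proof}

For a unit linear form $e$ and a compact set $K\subset\RR^2$, let $w_e(K)$ be the diameter of $e(K)$.

\begin{sublemma}\label{Swidth}
Let $\alpha,\beta:[0,1]\to\RR^2$ be continuous. Suppose that $\alpha$ is not constant and $\beta$ is not contained in a line. Then there are closed intervals $I,I'$ and forms $e,e'$ with
\[
w_e(\alpha I)>w_e(\beta I'),\qquad w_{e'}(\alpha I)<w_{e'}(\beta I').
\]
\end{sublemma}

\begin{proof}
Suppose not. Fix $t>0$ smaller than $\diam\alpha[0,1]$ and than $\min_ew_e(\beta[0,1])$. If $\diam\beta K<\diam\beta K'\le t$ for two intervals $K,K'$, choose $I$ with $\diam\alpha I$ strictly in between. Since $\diam=\max_ew_e$, our assumption forces
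\begin{equation}\label{mono}
w_e(\beta K)\le w_e(\alpha I)\le w_e(\beta K')\qquad\text{for all }e.
\end{equation}

Let $K_1$ be a minimal interval with $\diam\beta K_1=t$. Choose $e$ so that $e\beta$ has equal values at its two ends. Then $w:=w_e(\beta K_1)$ is already attained on a proper subinterval $K_0$, and $t_0:=\diam\beta K_0<t$. By \eqref{mono}, every interval $K$ with $t_0<\diam\beta K<t$ has $w_e(\beta K)=w$. Two nested intervals of this kind therefore have the same image under $e\beta$.

By alternately advancing the right end and the left end, we cover $[0,1]$ by a finite chain of such intervals in which consecutive ones are nested. Hence $w_e(\beta[0,1])=w\le t$, contrary to the choice of $t$.
\end{proof}

\subsection{Proof of Lemma~\ref{Lcross}}\label{Sproof}

Sublemma~\ref{Sleaf} applies to $W$. It also applies to $\hat m$-almost every leaf $W'$, through the ergodic components of $m$. The conditions that we impose on $b$ below are open, which gives the statement on translates.

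\emph{The expanding case.} Choose $b\subset W$ such that $\eta b$ is not contained in a line. Choose a path $a\subset W'$ on which $\eta$ is not constant. Apply Sublemma~\ref{Swidth} to $\alpha=\eta a$ and $\beta=\eta b$. The forms $e,e'$ are independent, and $\bigcup_nA^{-n}\ZZ^2$ is dense in $\RR^2$. So this group contains a vector $v$ with
\[
e(\beta I'+v)\subset\operatorname{int}e(\alpha I),\qquad e'(\alpha I)\subset\operatorname{int}e'(\beta I'+v).
\]
Two paths in this position must intersect, since they cross a parallelogram between different pairs of opposite sides. We have $\beta+v=\eta\gamma_vb$. The two inclusions persist when $\eta$ is replaced by $A^{-n}\tF^n$ with $n$ large, and this map is injective. Hence $a$ meets $\gamma_vb$.

\emph{The saddle case.} The limit $\psi=\lim\mu^n\ell\tF^{-n}$ is uniform. It is the unique function with $\psi\tF=\mu\psi$ and $\psi-\ell$ bounded, say by $C_0$. Thus $\tau$ is a twisted coboundary exactly when $\psi-\ell$ is periodic. This condition is the same for $F$ and for its iterates.

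For $k\in\ZZ^2$ put $\psi_k(z)=\psi(z+k)-\ell(k)$. Applying $\tF^{-n}$ shows that
\begin{equation}\label{cont}
|\psi_k-\psi_{k'}|\le2C_0|\mu|^n\qquad\text{if }k-k'\in A^n\ZZ^2.
\end{equation}
So $\psi_\om$ is defined by continuity for all $\om\in\Omega$. It satisfies $|\psi_\om-\ell|\le C_0$, and it is the uniform limit of $\mu^n\ell\circ G^n_\om-\ell(\om_n)$.

This has two consequences. First, $\psi_\om$ is constant on $W(z,\om)$. Second, the sets $\{\psi_\om>t\}$ and $\{\psi_\om<t\}$ are path connected, since each is a union of images of half-planes which all contain the points with $\pm\ell$ large.

Call a path-connected set \emph{spanning} if $\ell$ is bounded on it and $\ell'$ is unbounded in both directions. The leaves $W$ and $W'$ are spanning. A spanning set meets every path that goes from $\ell$ very negative to $\ell$ very positive. By connectedness we obtain:

\smallskip
\noindent$(*)$ \emph{A spanning subset of $\{\psi_\om=t\}$ meets every path from $\{\psi_\om<t\}$ to $\{\psi_\om>t\}$.}
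\smallskip

If $W'\subset\{\psi_{\om'}=t'\}$, then $W'+k\subset\{\psi_{\om'-k}=t'+\ell(k)\}$. Each group $\ell(A^n\ZZ^2)$ is dense in $\RR$, so the pairs $(\om'-k,t'+\ell(k))$ are dense in $\Omega\times\RR$. Suppose that some $\psi_\om$ takes different values at the ends of an arc $b\subset W$. Then by $(*)$ some $W'+k$ meets $b$, so $W'$ meets $b-k$, and we are done.

It remains to exclude the possibility that every $\psi_\om$ is constant on $W$. In that case the same holds on all integer translates of $W$, and the values of $\psi$ on these translates are dense in $\RR$. We claim that
\begin{equation}\label{order}
\psi(z)>\psi(z')\quad\Longrightarrow\quad\psi(z+k)\ge\psi(z'+k)\quad\text{for all }k\in\ZZ^2.
\end{equation}
Take a translate $W''$ on which $\psi$ lies strictly between $\psi(z')$ and $\psi(z)$, and let $t$ be the value of $\psi_k$ on it. The point $z$ can be joined to the region of large $\ell$ without meeting $W''$. If $\psi_k(z)<t$, it could also be joined to the region of very negative $\ell$, which is impossible. So $\psi_k(z)\ge t$. Likewise $\psi_k(z')\le t$, and \eqref{order} follows.

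If $\ell(k)>0$, then $\psi(z+k)\ge\psi(z)$. Otherwise \eqref{order} would make $j\mapsto\psi(z+jk)$ non-increasing, although $\psi-\ell$ is bounded. Now let $k$ be arbitrary, and choose $k'\in A^n\ZZ^2$ with $\ell(k)-1/n<\ell(k')<\ell(k)$. By \eqref{cont},
\[
\psi(z+k)\ge\psi(z+k')\ge\psi(z)+\ell(k')-2C_0|\mu|^n.
\]
Hence $\psi(z+k)\ge\psi(z)+\ell(k)$. Using $-k$ as well gives equality. So $\psi-\ell$ is periodic, contrary to the hypothesis. \qed

\section{Decomposition into Patches: Proof of Lemma~\ref{Lpatch}}

In this section $C$ denotes large constants and $c$ small constants, depending only on $r$. To \emph{rescale} a rectangle means to precompose with an affine map from $Q$ onto it.

Choose $\ve$ so small that $\ve^{k-1}\|D^kg\|\le\Lambda^p$ for $k\le r$, and that $\ve$ times the Lipschitz constant of $\log J_p$ is at most $1$. Put $f=g\sigma$. Since $\|D\sigma\|\ge|\sigma|/2$ everywhere,
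\[
\|D^kf\|\le C\Lambda^p|\sigma|\quad(1\le k\le r),\qquad\|Df\|\ge\Lambda^{-p}|\sigma|/2,
\]
and $\log|\det Df|$ is $2$-Lipschitz. We subdivide in five steps.

\emph{Step 1: polynomial approximation.} Cut $Q$ into equal squares with side comparable to $c\Lambda^{-2p/(r-1)}$, and rescale. Each resulting map $f_1$ satisfies $\sup\|D^rf_1\|\le c\inf\|Df_1\|$. So $Df_1$ differs from its Taylor polynomial of degree $r-2$ by at most $\frac12\inf\|Df_1\|$. Put $b=\sup\|Df_1\|$. The inequalities of Markov and Remez \cite{BG} for polynomials of bounded degree give
\begin{equation}\label{remez}
\|D^kf_1\|\le Cb\quad(1\le k\le r),\qquad\operatorname{area}\{\|Df_1\|\le tb\}\le Ct^{1/C}.
\end{equation}

\emph{Step 2: bounded distortion.} Take the maximal dyadic squares $S\subset Q$ whose side $t_2$ is at most $c\min_S\|Df_1\|/b$. The function $\|Df_1\|/b$ is positive and $C$-Lipschitz. So these squares tile $Q$, and $t_2\ge\|Df_1\|/(Cb)$ on $S$. By \eqref{remez}, the squares with $t_2\le t$ have total area at most $Ct^{1/C}$. After rescaling $S$, and if $c$ is small, we get a map $f_2$ with
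\[
\|D^kf_2\|\le l_2/100\quad(2\le k\le r),\qquad\text{where }l_2=\|Df_2(0)\|.
\]

\emph{Step 3: straightening.} Apply isometries to the source and the target so that $Df_2(0)$ is diagonal with first entry $l_2$. Let $f_2^{(1)}$ be the first coordinate of $f_2$, and put
\[
\Psi(q)=\big(f_2^{(1)}(q)/l_2,\ q^{(2)}\big).
\]
Then $\|D\Psi-I\|\le1/50$. So $\Psi$ maps the square diffeomorphically onto a domain whose boundary has length at most $5$, and the derivatives of $\Psi^{\pm1}$ up to order $r$ are bounded by $C$.

Tile this domain, up to a null set, by the maximal dyadic squares it contains. Those with side $t_3\le t$ lie within $3t$ of the boundary, so their total area is at most $Ct$. Rescaling such a square for the map $f_2\Psi^{-1}$ gives, up to a translation,
\[
f_3(x,y)=(lx,\ u(x,y)),\qquad l=t_3l_2,\qquad\|D^ku\|\le Cl\quad(1\le k\le r).
\]
Put $w=\sup|\partial_yu|$. The determinant $l\,\partial_yu$ varies by a bounded factor, and $w\le Cl$. So at every point the singular values of $Df_3$ are comparable to $l$ and $w$. The changes of variable made so far have derivatives bounded by $C$. Hence
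\begin{equation}\label{sing}
l\le Cs_1\le C\Lambda^p\ve,\qquad w\le Cs_2,
\end{equation}
where $s_1\ge s_2$ are the singular values of $Df$ at any point of the corresponding piece.

\emph{Step 4: cutting to size.} Let $\alpha$ and $\beta$ be the largest powers of $2$ with
\[
\alpha\le\min(1,\ve/l),\qquad\beta\le\alpha^{1/r}\min(1,\ve/w).
\]
Cut $Q$ into rectangles of size $\alpha\times\beta$, and rescale to get $f_4$. We claim that
\begin{equation}\label{four}
\|Df_4\|\ge\alpha l,\qquad\|D^kf_4\|\le C\alpha l\quad(1\le k\le r).
\end{equation}
The lower bound is clear, and so is the upper bound for any derivative that involves $x$. The first derivative in $y$ is at most $\beta w\le\min(w,\ve)\le C\alpha l$. The $r$-th derivative in $y$ is at most $C\beta^rl\le C\alpha l$. The intermediate derivatives in $y$ are then bounded by the Landau--Kolmogorov inequality on $[0,1]$.

\emph{Step 5: normalization.} Cut $Q$ into equal squares of a small side $c$, and rescale once more. Let $\theta$ be the composition of all the changes of variable. By \eqref{four} and $\alpha l\le\ve$, the map $f\theta$ satisfies the derivative bounds of an $\ve$-patch, and $\|D\theta\|\le\frac12$. The only factor of $\theta$ that is not affine is $\Psi^{-1}$. So $\log|\det D\theta|$ and $\log|\det D(f\theta)|$ are $Cc$-Lipschitz. This proves (a).

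Finally,
\[
|\det D\theta|\ge C^{-1}\Lambda^{-4p/(r-1)}\,t_2^2\,t_3^2\,\alpha\beta.
\]
By \eqref{sing}, $\alpha\beta\ge C^{-1}\Lambda^{-p/r}\min(1,\ve/s_1)\min(1,\ve/s_2)$. So (b) holds with
\[
R=\frac{5p\log\Lambda}{r-1}+C+2\log\frac1{t_2}+2\log\frac1{t_3}.
\]
The area bounds of Steps 2 and 3 give (c). \qed

\end{document}
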